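\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
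\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\title{Nontrivial fibers over interior points for bounded holomorphic functions on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fibers of the spectrum of $H^\infty(\Omega)$ over interior points of a bounded convex domain $\Omega\subset\C^n$. Aron, Cole and Gamelin conjectured that, when $\Omega$ is the unit ball of a finite dimensional Banach space, such a fiber contains only the point evaluation. We disprove this. We construct a bounded convex domain in $\C^{20}$, and a norm on $\C^{231}$, for which the fiber over an interior point contains $2^{\mathfrak c}$ characters. In particular, the cluster value theorem can fail at an interior point of a finite dimensional ball. The proof rests on averaging operators, supported on chains of faces of a convex set, which asymptotically preserve holomorphy and can be iterated with controlled bounds.
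\end{abstract}

\section{Introduction}
\label{sec:Intro}

Let $\Omega\subset\C^n$ be a bounded domain and $H^\infty(\Omega)$ the Banach algebra of bounded holomorphic functions on it. The characters of this algebra are sorted according to their values on the coordinate functions. The \emph{fiber} over $z$ is
\[
  \calM_z(\Omega)=\left\{\varphi : \varphi \text{ is a character of } H^\infty(\Omega),\ \varphi(\zeta_i)=z_i,\ i=1,\ldots,n\right\}.
\]
Over a boundary point the fiber is very large, already for the disc. Over a point $z\in\Omega$ it contains the evaluation at $z$, and one may ask whether it contains anything else. For the unit ball of a finite dimensional Banach space, Aron, Cole and Gamelin \cite[page 88]{ACG} wrote that it is expected not to. This is restated as a conjecture by Dimant and Singer \cite[Section 5]{DS}. Our purpose is to show that it is false.

The known positive results come from a stronger property, which goes back to Gleason \cite{Gleason}: every $F\in H^\infty(\Omega)$ can be written as $F=F(z)+\sum_i(\zeta_i-z_i)F_i$ with $F_i\in H^\infty(\Omega)$. On a convex domain the natural candidates are the path integrals
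\[
  F_i(\zeta)=\int_0^1\partial_iF(z+t(\zeta-z))\diff t.
\]
Leibenzon proved that they are bounded if the boundary is of class $C^2$; see \cite{Henkin}. Grang\'e \cite{Grange} lowered the regularity to $C^{1+\eps}$, and Lemmers and Wiegerinck \cite{LW} extended this to $\C$--convex domains. We refer to \cite{Clos} for domains on which $\bar\partial$ can be solved with uniform estimates. On a general convex domain the path integrals are only known to grow at most logarithmically.

In the negative direction, Sibony \cite{Sibony} found a pseudoconvex domain all of whose bounded holomorphic functions extend to a larger one, and Backlund and F\"allstr\"om \cite{BF} gave domains without Gleason's property. These domains are not convex. Very recently Pan, Wang and Yu \cite{PWY} showed that the corona theorem fails on the ball and on the polydisc. Both have Gleason's property, so the characters responsible for this failure lie over the boundary. Fibers are also the subject of the cluster value problem \cite{ACGLM,CGMS}, which asks whether every value of a function on a fiber is one of its cluster values at the base point. At an interior point of a finite dimensional ball, this is equivalent to the conjecture above.

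We construct a bounded convex domain $\Omega\subset\C^{20}$ containing the origin, a function $f\in H^\infty(\Omega)$, and a character $\varphi$ such that
\begin{equation}
\label{eq:Goal}
  \varphi(\zeta_i)=0, \quad i=1,\ldots,20, \qquad f(0)=0, \qquad \varphi(f)=\tfrac12 .
\end{equation}
We obtain the same at an interior point of the unit ball of a norm on $\C^{231}$; see Theorem~\ref{thm:Main}. Notice that \eqref{eq:Goal} says more than the failure of Gleason's property. It implies that no power of $f$ lies even in the closure of the ideal generated by the coordinates.

To prove \eqref{eq:Goal} we look for probability measures that almost annihilate this ideal and are concentrated where $f$ is close to $1/2$. We work in a truncated tube over a convex set $P\subset\R^{20}$. Along a path in $\partial P$ we place a graph made of exposed faces. To it we attach a polynomial, bounded by an absolute constant, and a positive measure under which this polynomial has mean $1/2$. Averaging with respect to this measure turns bounded holomorphic functions into functions that are almost holomorphic along the path. The graph can itself be traversed by a path, and so the construction can be repeated at ever finer scales. The polynomials of different scales are almost uncorrelated, and their average concentrates at $1/2$.

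Some of the ingredients are classical. The use of averages to rule out a B\'ezout identity goes back to Cole; see \cite[Chapter 4]{Gamelin}. Measures on tori whose spectrum avoids a cone are a familiar tool in the polydisc \cite{Rudin}. We also use the approximation formula of Baouendi and Treves \cite{BT}.

Section~\ref{sec:Notation} fixes the notation. The construction at one scale is carried out in Section~\ref{sec:Chain} and iterated in Section~\ref{sec:Iteration}. The main result is proved in Section~\ref{sec:Fibers}. The proofs of two elementary lemmas are left to the appendices.

\section{Notation and preliminaries}
\label{sec:Notation}

From now on $n=20$ and $r=1/200$. Points of $\C^n$ are written as $\zeta=x+\ii y$, and $\zeta^2=\sum_i\zeta_i^2$. We set
\[
  X=\{x\in\R^n:|x|<5r\},\qquad X_\delta=\{x\in\R^n:|x|<5r-\delta\}.
\]
For a real affine function $\alpha$ on $\R^n$ we put $a_\alpha(\zeta)=\nabla\alpha\cdot\zeta+\ii\alpha(0)$, so that $\IM a_\alpha(\zeta)=\alpha(y)$. A \emph{path} is a piecewise $C^1$ map $\gamma:[0,1]\to\R^n$, and we use the same letter for its image.

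\subsection{Tubes and unit balls}

A \emph{base} is a compact convex set $P$ with $\{|y|\le r\}\subset P\subset\{|y|<2r\}$. Its truncated tube is $\calW(P)=\overline X+\ii P$. Notice that $|\zeta|\le6r$ on $\calW(P)$.

Let $\bbV=\C\times\C^n\times\operatorname{Sym}_n(\C)$, which has dimension $231$. Its points are $v=(v_0,v',v'')$, and we measure $(v',v'')$ in the Euclidean norm of the entries. Define $V(\zeta)=(1,\zeta,\zeta\zeta^\top)$ and, with $\eps_*=10^{-5}$,
\[
  \calB(P)=\conv\left\{cV(\zeta),\ (1+\eps_*)cV(0) : |c|=1,\ \zeta\in\calW(P)\right\}.
\]
This set is compact, convex, balanced, and spans $\bbV$. Thus, it is the closed unit ball of a norm, and $V(0)$ lies in its interior. It depends continuously on $P$ in the Hausdorff metric. Functions on $\bbV$ will be regarded as functions of $\zeta$ by composition with $V$. If $v_0\ne0$ we set
\[
  \zeta(v)=v'/v_0,\qquad S_\alpha(v)=\nabla\alpha^\top\left(v''/v_0-\zeta(v)\zeta(v)^\top\right)\nabla\alpha .
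\]
In particular, $\zeta(V(\zeta))=\zeta$ and $S_\alpha(V(\zeta))=0$. For a path $\gamma$ and $\delta>0$ we shall need the open set
\[
  \Sigma_\delta(\gamma)=\left\{v\in\bbV:|v_0|>1/2,\ \dist(\IM\zeta(v),\gamma)<\delta\right\}.
\]

Let $v\in\calB(P)$ with $|v_0|\ge1/2$. We fix a representation $(|v_0|/v_0)v=\E[cV(\zeta)]$, where $(c,\zeta)$ is a random variable with finitely many values. For each of these values either $|c|=1$ and $\zeta\in\calW(P)$, or $|c|=1+\eps_*$ and $\zeta=0$. We put
\[
  \vartheta=\E|c-1|^2,\qquad \var(\alpha)=\E|a_\alpha-\E a_\alpha|^2 .
\]
The following estimates will allow us to pass from the tube to the ball. They are proved in Appendix~\ref{app:Moments}.

\begin{lemma}[moment estimates]
\label{lem:Moments}
In this setting, every real affine function $\alpha$ satisfies
\begin{equation}
\label{eq:Moments1}
  |a_\alpha(\zeta(v))-\E a_\alpha|\le2\sqrt{\vartheta\var(\alpha)},\qquad |S_\alpha(v)|\le8\var(\alpha).
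\end{equation}
If, in addition, $1/2\le|\nabla\alpha|\le2$ and $\min_P\alpha=0$, then
\begin{equation}
\label{eq:Moments2}
  -20\log|v_0|+\IM a_\alpha(\zeta(v))+\RE S_\alpha(v)\ge\tfrac12\left(\E\alpha(y)+\var(\alpha)+\vartheta\right).
\end{equation}
\end{lemma}

\subsection{CR functions along paths and on graphs}

Let $Q=X\times(0,1)$, and for a path $\gamma$ define
\[
  \calL_\gamma g=\partial_\tau g-\ii\gamma'(\tau)\cdot\nabla_xg .
\]
We say that $U\in L^\infty(Q)$ is \emph{CR along} $\gamma$ if $\int_QU\calL_\gamma g=0$ for all $g\in C_0^\infty(Q)$. The basic example is $U=F(x+\ii\gamma(\tau))$ with $F$ holomorphic. A CR function has a representative for which $\tau\mapsto U(\cdot,\tau)$ is weak-$*$ continuous on $[0,1]$, and we always use this one. It satisfies
\begin{equation}
\label{eq:CR}
  \frac{\diff}{\diff\tau}\int Ug\diff x=\int U\calL_\gamma g\diff x
\end{equation}
whenever $g$ is smooth and compactly supported in $x$ and piecewise $C^1$ in $\tau$.

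Let $\Gamma$ be a finite graph whose vertices are points of $\R^n$ and whose edges are segments. A \emph{CR function on $\Gamma$ over $X_\delta$} consists of a function $u_p\in L^\infty(X_\delta)$ for each vertex $p$ and, for each edge, a bounded function that is CR along this edge, for $x\in X_\delta$, and has the functions $u_p$ as its end values. We denote the whole collection by $u(x,y)$, $y\in\Gamma$.

The next result is the formula of \cite{BT} in our setting. We include its short proof.

\begin{lemma}[approximation]
\label{lem:BT}
Let $U$ be CR along $\gamma$, let $I\subset[0,1]$ be an interval, and let $\delta>\diam\gamma(I)$. There are entire functions $G_R$ such that $G_R(x+\ii\gamma(\tau))$ is bounded on $X_\delta\times I$, uniformly in $R\ge1$, and for each $\tau\in I$ it converges to $U(x,\tau)$ for almost every $x\in X_\delta$ as $R\to\infty$. In particular, $U(\cdot,\tau_1)=U(\cdot,\tau_2)$ on $X_\delta$ if $\tau_1,\tau_2\in I$ and $\gamma(\tau_1)=\gamma(\tau_2)$.
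\end{lemma}
\begin{proof}
Choose $\delta'>0$ with $\delta-\delta'>\diam\gamma(I)$, and $\phi\in C_0^\infty(X)$ with $\phi=1$ on $X_{\delta'}$. Set
\[
  G_R(\zeta;\tau)=(R/\pi)^{n/2}\int\ee^{-R(\zeta-x-\ii\gamma(\tau))^2}\phi(x)U(x,\tau)\diff x .
\]
By \eqref{eq:CR}, $\partial_\tau G_R$ is given by the same integral with $\phi$ replaced by $-\ii\gamma'\cdot\nabla\phi$. Let $\zeta=x_0+\ii\gamma(\tau_0)$ with $x_0\in X_\delta$ and $\tau_0\in I$. For $\tau\in I$ and $x$ in the support of $\nabla\phi$,
\[
  \RE(\zeta-x-\ii\gamma(\tau))^2\ge(\delta-\delta')^2-(\diam\gamma(I))^2>0 .
\]
Hence $G_R(\zeta;\tau)-G_R(\zeta;\tau_0)\to0$ uniformly. Since $G_R(\zeta;\tau_0)$ is the Gaussian mollification of $\phi U(\cdot,\tau_0)$ at $x_0$, we may take $G_R=G_R(\cdot;\tau)$ for any fixed $\tau\in I$.
\end{proof}

Finally, $\fm_\gamma$ denotes the image of Lebesgue measure on $Q$ under $(x,\tau)\mapsto(x+\ii\gamma(\tau),\tau)$. All our measures on $\C^n\times[0,1]$ are supported in one compact set, and their convergence is weak convergence. If the positive measures $\fm_\nu$ converge to $\fm_\gamma$ and $|F_\nu|\le1$, then a subsequence of $F_\nu\fm_\nu$ converges to $U\fm_\gamma$ for some $U$ with $|U|\le1$. This convergence can be tested against bounded functions that are continuous except at finitely many values of $\tau$.

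\section{A chain of faces}
\label{sec:Chain}

In this section $P$ is a base and $\gamma$ is a path in $\partial P$. Given a small $\varrho>0$ we shall construct a graph, a polynomial, and a measure. The last two depend on an integer $T$, which is sent to infinity after all other parameters have been fixed.

\subsection{The graph}

Let us first replace $\gamma$ by a polygon whose sides are exposed. The proof of this fact is in Appendix~\ref{app:Polygon}.

\begin{lemma}[exposed polygon]
\label{lem:Polygon}
For every small $\varrho>0$ there are $L\ge4$ and a polygonal path $\beta$, affine between its vertices $y_\ell=\beta(\ell/L)$, $0\le\ell\le L$, with the following properties. We have $|\beta-\gamma|\le\varrho$ and $|y_\ell-y_{\ell-1}|\le\varrho$, and the length of $\beta$ is bounded independently of $\varrho$. Moreover, for $1\le\ell\le L$ there is an affine function $h_\ell$, with $|\nabla h_\ell|=1$, that vanishes at $y_{\ell-1}$ and $y_\ell$ and is positive on $P$ and at the other vertices.
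\end{lemma}

Fix an integer $K\ge3$ with $L\le\varrho\sqrt K$. We replace the polygon by $K^2$ \emph{strands} $k\in\{1,\ldots,K^2\}$, which we identify with the pairs $(k',k'')\in\{1,\ldots,K\}^2$. The \emph{position} of strand $k$ at step $\ell$ is $k$ if $\ell\in\{0,L\}$. For $0<\ell<L$ it is $k'$ if $\ell$ is odd and $k''$ if $\ell$ is even. A \emph{node} is a pair $(\ell,i)$, where $i$ is the position of some strand at step $\ell$. It is \emph{inner} if $0<\ell<L$, and then exactly $K$ strands pass through it.

The \emph{link} $e=(k,\ell)$, $1\le\ell\le L$, joins the nodes of strand $k$ at steps $\ell-1$ and $\ell$. We say that it belongs to \emph{layer} $\ell$. Two different links have at most one node in common. We give each link a sign and a label,
\[
  s_e=(-1)^\ell,\qquad t_e=4k+(\ell\bmod2).
\]
Different links in the same layer, or in consecutive layers, have different labels.

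We now place these objects in $\R^n$. Choose successively subspaces $H_0,\ldots,H_L$ of dimension $8$, so that $H_\ell$ is orthogonal to $\nabla h_\ell$ and $\nabla h_{\ell+1}$ and meets
\[
  H_{\ell-1}+\operatorname{span}\{y_\ell-y_{\ell-1},\,y_{\ell+1}-y_\ell\}
\]
only at zero. Undefined terms are omitted. This is possible because $n-2\ge8+10$. Then $h_\ell$ vanishes on $y_{\ell-1}+H_{\ell-1}$ and on $y_\ell+H_\ell$, and an affine function on $\R^n$ can be prescribed independently on these two sets.

Identify $y_\ell+H_\ell$ affinely with $\R^2\times\R^3\times\R^3$. We put the node $p=(\ell,i)$ at $((i,i^2),0,0)$. For every link $e$ that ends at $p$ we add two points, the \emph{fins} of $e$ at $p$:
\[
  p_e^+=\left((i,i^2),(1,t_e,t_e^2),0\right),\qquad p_e^-=\left((i,i^2),0,(1,t_e,t_e^2)\right).
\]
The nodes at step $\ell$ and their fins form the \emph{cluster} $\ell$. We scale the identification so that this cluster lies within $\varrho/L$ of $y_\ell$, and so that each $h_\ell$ is positive on all clusters other than $\ell-1$ and $\ell$.

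The graph $\Gamma$ has the nodes and fins as its vertices. Its edges are the links and the segments $[p,p_e^\pm]$. We set $P'=\conv(P\cup\Gamma)$, which is a base if $\varrho$ is small. By $\Phi_e$ we denote the set made of the two nodes of $e$ and its four fins.

Every triple $(q_0,q_+,q_-)$ of real polynomials of degree at most two determines an affine function on a cluster, with values $q_0(i)$ at $p$ and $q_0(i)+q_\pm(t_e)$ at $p_e^\pm$. On the two clusters of a layer the triples can be chosen independently. It follows that, for different links of one layer,
\begin{equation}
\label{eq:Independent}
  \Phi_e\cup\Phi_{e'}\ \text{ is affinely independent.}
\end{equation}
Let us say that an affine function \emph{splits $e$ at $p$} if its values at $p_e^+$ and $p_e^-$ are nonzero and of opposite signs.

\begin{lemma}[faces]
\label{lem:Faces}
There are affine functions $\alpha_e$, one for each link, and $\pi_{e,e'}$, one for each pair of different links of a layer, such that:
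\begin{enumerate}[(1)]
  \item $\alpha_e$ vanishes on $\Phi_e$, and is positive on $P$ and at all other vertices. The gradients $\nabla\alpha_e$ are linearly independent over $\mathbb Q$, and $3/4\le|\nabla\alpha_e|\le5/4$.
  \item If $e$ and $e'$ are the two links of a strand at an inner node $p$, then $\alpha_e-\alpha_{e'}$ splits at $p$ the links of all other strands through $p$.
  \item $\pi_{e,e'}$ vanishes on $\Phi_e\cup\Phi_{e'}$. At each node of $e$ or $e'$, it splits all links that end there, other than $e$ and $e'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e$ be in layer $\ell$. On each of the two clusters of this layer define $b_e$ by
\[
  q_0(i)=(i-i_e)^2,\qquad q_\pm(t)=(2\pm s_e)(t-t_e)^2,
\]
where $i_e$ is the position of the node of $e$ in that cluster. Set $\alpha_e=\theta_e(h_\ell+\sigma b_e)$, with a small common $\sigma>0$ and generic $\theta_e\in[1,1.1]$. This gives (1).

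For (2) we may assume that $s_e=1$. At the fins of a link with label $t$,
\[
  \alpha_e-\alpha_{e'}=\sigma\left(\theta_e(2\pm1)(t-t_e)^2-\theta_{e'}(2\mp1)(t-t_{e'})^2\right).
\]
If this link is on another strand, the numbers $|t-t_e|$ and $|t-t_{e'}|$ are at least $3$ and differ by $1$. Since $1.1\cdot16/9<3$, the signs are opposite.

For (3) take $q_0=0$ and $q_\pm(t)=\pm(t-t_e)(t-t_{e'})$ on both clusters.
\end{proof}

In particular, $\alpha_e\ge0$ on $P'$ and $\Gamma\subset\partial P'$.

\subsection{The frequencies}
\label{sub:Frequencies}

Each link will carry an exponential, multiplied by cutoff functions. Up to $2K$ of these exponentials have modulus one over the same node. The cutoffs are designed so that, wherever two of them are switched on, all those of lower frequency cancel in pairs.

We first describe the frequencies formally. They will be elements of a free abelian group $\bbG$, whose generators we call \emph{symbols}. Each symbol has a \emph{rank}, and each link $e$ has a set $\calC(e)\subset\bbG$ of \emph{cutoffs}, which is initially empty. For $j=1,\ldots,K^2$, \emph{stage} $j$ consists of two steps.
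\begin{enumerate}[1.]
  \item Create a symbol $\omega_e$ for each link $e$ of strand $j$. These symbols have the same rank, higher than all the existing ones.
  \item For every inner node $p$ of strand $j$, let $e_\pm$ be the links of this strand at $p$, with $s_{e_\pm}=\pm1$. Put
  \[
    \eta_{j,p}=\omega_{e_+}-\omega_{e_-},\qquad \calG_{j,p}=\{\eta_{j,p}\}\cup\calC(e_+)\cup\calC(e_-).
  \]
  Consider each $\xi\in\calG_{j,p}$, and each unordered pair $\{e,e'\}$ of different links of one layer that end at $p$ and lie on strands larger than $j$. For them create a symbol $\lambda$, of rank higher than all the existing ones. Add $\lambda$ to $\calC(e)$ and $\lambda-\xi$ to $\calC(e')$.
\end{enumerate}
The rank of a nonzero element of $\bbG$ is the highest rank among its symbols. All cutoffs of $e$ have lower rank than $\omega_e$. We denote by $\Lambda_e$ the subgroup generated by $\calC(e)$. For an inner node $p$, we denote by $\Lambda_p$ the subgroup generated by the sets $\calG_{j,p}$ of the strands through $p$.

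Next, we fix the shape of the cutoff functions. Let $\chi(z)=(2+z+z^{-1})/4$ and $\epsilon=1/(10LK^2)$. For nonzero complex numbers $Z_\lambda$, $\lambda\in\calC(e)$, put
\[
  \chi_e=\prod_{\lambda\in\calC(e)}\chi(Z_\lambda)^{d_{j(\lambda)}},
\]
where $j(\lambda)$ is the stage at which the cutoff was created. The integers $d_j$, together with numbers $\epsilon_j\in(0,\epsilon]$, are chosen recursively so that
\begin{align}
\label{eq:epsj}
  &|\chi_e-1|\le\epsilon &&\text{if $e$ is on strand $j$ and $|Z_\lambda-1|\le\epsilon_j$ for all $\lambda\in\calC(e)$},\\
\label{eq:dj}
  &\chi(z)^{d_j}\le\epsilon/2 &&\text{if $|z|=1$ and $|z-1|\ge\epsilon_j/8$}.
\end{align}
This is possible because \eqref{eq:epsj} involves only $d_1,\ldots,d_{j-1}$. When $\xi\mapsto Z_\xi$ is multiplicative we can expand $\chi_e=\sum_{\xi\in\Lambda_e}c_e(\xi)Z_\xi$. The coefficients are nonnegative and add up to one.

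Let $\kappa$ be a product Fej\'er kernel on the torus $\widehat\bbG$. Then $\kappa\ge0$, and $\hat\kappa$ is even, with $0\le\hat\kappa\le\hat\kappa(0)=1$ and finite support $\mathbb S\subset\bbG$. We take its degree so large that, for every link,
\begin{equation}
\label{eq:Fejer}
  \sum_{\xi\in\Lambda_e}c_e(\xi)\hat\kappa(\omega_e+\xi)\ge1-\varrho .
\end{equation}

We now realize the elements of $\bbG$ as affine functions, which we denote by the same letters. If $e$ is on strand $k$, and $\lambda$ was created for $\xi$ and $\{e,e'\}$, then
\[
  \omega_e=N_k\alpha_e,\qquad \lambda=M_\lambda\pi_{e,e'}+\lambda^0 .
\]
Here $\lambda^0$ is an affine function that vanishes on $\Phi_e$ and equals $\xi$ on $\Phi_{e'}$. It exists by \eqref{eq:Independent}, since by induction $\xi$ vanishes at the common node. With this choice
\begin{equation}
\label{eq:Vanish}
  \omega_e\text{ and all elements of }\calC(e)\text{ vanish on }\Phi_e .
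\end{equation}
The \emph{leading part} of a nonzero element of $\bbG$ is obtained by keeping only its symbols of highest rank, and replacing $\omega_e$ by $\alpha_e$ and $\lambda$ by $\pi_{e,e'}$.

The \emph{magnitudes} $N_k\in\N$ and $M_\lambda>0$ are chosen in order of increasing rank, each one large in terms of the previous ones. We require the following.
\begin{enumerate}[$\bullet$]
  \item We have $\nabla\xi\ne0$ for all $\xi\in\bbG\setminus\{0\}$. By Lemma~\ref{lem:Faces}(1), this excludes only countably many values of each $M_\lambda$.
  \item Each element of $\bbG$ that occurs in the proof of Lemma~\ref{lem:Forbidden} has, at every vertex, the sign of its leading part, provided the latter is not zero there. These elements form a finite set that does not depend on the magnitudes.
  \item Each $N_k$ satisfies the lower bounds that appear in the proof of Proposition~\ref{prop:Polynomial}. They involve only magnitudes of lower rank, and do not involve $T$.
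\end{enumerate}
Finally, we define the entire functions
\[
  Z_\xi(\zeta)=\exp(\ii Ta_\xi(\zeta))=\exp\left(\ii T\nabla\xi\cdot x-T\xi(y)\right),\qquad\xi\in\bbG .
\]

\begin{lemma}[adapted basis]
\label{lem:Basis}
Let $e$ be a link of strand $k$ that ends at an inner node $p$. Then $\Lambda_p$ has a basis whose elements have different ranks, and which contains $\calC(e)$ and $\eta_{k,p}$. The leading part of every other element of this basis splits $e$ at $p$.
\end{lemma}
\begin{proof}
Two of the generators of $\Lambda_p$ have the same rank only if they are of the form $\lambda$ and $\lambda-\xi$, and were created for two links that both end at $p$. Since these links have only one common node, $\xi$ is also one of the generators, and it has lower rank. Thus we may discard one of the two, and we never discard a cutoff of $e$. By induction on the rank the remaining elements generate $\Lambda_p$. They are independent because their ranks differ. A remaining cutoff that is not in $\calC(e)$ was created for a pair that does not contain $e$. The last claim then follows from Lemma~\ref{lem:Faces}(2) and (3).
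\end{proof}

We say that $\xi$ is \emph{forbidden} at a node $p$ if $\xi(p)=0$ and $\xi$ is negative at some vertex adjacent to $p$.

\begin{lemma}[forbidden frequencies]
\label{lem:Forbidden}
Let $e$ and $e'$ be the two links of a strand at an inner node $p$. The following elements of $\mathbb S$ are forbidden at $p$:
\begin{enumerate}[(1)]
  \item Those in $\Lambda_e\setminus\{0\}$, and those in $-\omega_e+\Lambda_e$.
  \item Those in $\omega_e+\Lambda_p$ that belong neither to $\omega_e+\Lambda_e$ nor to $\omega_{e'}+\Lambda_{e'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
All of these vanish at $p$ by \eqref{eq:Vanish}. The leading part of a nonzero element of $\Lambda_e$ splits $e'$ at $p$, by Lemma~\ref{lem:Faces}(3). The leading part of an element of $-\omega_e+\Lambda_e$ is $-\alpha_e$, which is negative at the other end of $e'$. This proves (1).

For (2), let $\eta=\omega_e-\omega_{e'}$ and use Lemma~\ref{lem:Basis} to write
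\[
  \xi=\omega_e+m\eta+\xi_0+\xi_1 .
\]
Here $\xi_0\in\Lambda_e$, and $\xi_1$ is a combination of the other basis elements. Suppose first that $m=0$, or that $\xi_1$ has higher rank than $\eta$. Then $\xi_1\ne0$. At the fins of $e$ the function $\xi$ coincides with $m\eta+\xi_1$, whose leading part is that of $\xi_1$ and splits $e$ at $p$. Thus $\xi$ is forbidden.

In the remaining case the leading part of $\xi$ is $(1+m)\alpha_e-m\alpha_{e'}$. It is negative at the other end of $e$ if $m\ge1$, and at the other end of $e'$ if $m\le-2$. If $m=-1$, then $\xi-\omega_{e'}\in\Lambda_p$ has lower rank than $\eta$. Its expansion in the basis adapted to $e'$ does not contain $\eta$, and the first case applies with $e'$ in place of $e$.
\end{proof}

\subsection{Bound on the jumps}

CR functions have no energy at forbidden frequencies.

\begin{lemma}[decay]
\label{lem:Decay}
Let $\xi$ be forbidden at $p$ and $g\in C_0^\infty(X_\delta)$. Then $\int u_p\,g\,\ee^{-\ii T\nabla\xi\cdot x}\diff x\to0$ as $T\to\infty$, uniformly over CR functions $u$ on $\Gamma$ over $X_\delta$ with $|u|\le1$.
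\end{lemma}
\begin{proof}
Let $p'$ be adjacent to $p$ with $\xi(p')<0$. Denote by $I(t)$ the integral with $u_p$ replaced by $u(\cdot,p+t(p'-p))$. By \eqref{eq:CR} we have $I'=T|\xi(p')|I+O(1)$. Therefore $I(0)=\ee^{-T|\xi(p')|}I(1)+O(1/T)$.
\end{proof}

Let us now define the weights. We regard the elements of $\bbG$ as characters of $\widehat\bbG$. For a subgroup $\Lambda\subset\bbG$, let $\fh_\Lambda$ be the Haar probability measure of its annihilator, so that $\hat\fh_\Lambda$ is the indicator function of $\Lambda$. To a measure $\varpi$ on $\widehat\bbG$ we associate the trigonometric polynomial
\[
  [\varpi](x)=\sum_{\xi}\hat\kappa(\xi)\hat\varpi(\xi)\ee^{\ii T\nabla\xi\cdot x}.
\]
This is the value of $\kappa*\varpi$ at a point of $\widehat\bbG$, and so $|[\varpi]|\le[|\varpi|]$. It is bounded uniformly in $T$, and it converges weak-$*$ to the constant $\varpi(\widehat\bbG)$ as $T\to\infty$. The weight of the link $e$ is
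\begin{equation}
\label{eq:Weight}
  \rho_e=\left[(1+s_e\RE\omega_e)\fh_{\Lambda_e}\right]
  =\sum_{\xi\in\Lambda_e}\hat\kappa(\xi)\ee^{-\ii T\nabla\xi\cdot x}+\frac{s_e}2\sum_{\xi\in\pm\omega_e+\Lambda_e}\hat\kappa(\xi)\ee^{-\ii T\nabla\xi\cdot x}.
\end{equation}
It is nonnegative and converges weak-$*$ to $1$. By \eqref{eq:Vanish} it is constant in the direction of $e$.

The weights of the two links of a strand do not match at their common node. The $K$ mismatches, however, are orthogonal.

\begin{proposition}[bound on the jumps]
\label{prop:Jump}
Let $p$ be an inner node and $g\in C_0^\infty(X_\delta)$. Then
\[
  \limsup_{T\to\infty}\ \sup_u\left|\int u_p\,g\sum(\rho_{e_+}-\rho_{e_-})\diff x\right|\le\frac{\sqrt K}2\|g\|_{L^1}.
\]
The sum runs over the strands through $p$, and the supremum over CR functions on $\Gamma$ over $X_\delta$ with $|u|\le1$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:Decay} we may add or remove terms $\ee^{-\ii T\nabla\xi\cdot x}$ with $\xi$ forbidden at $p$. By Lemma~\ref{lem:Forbidden}(1), this reduces $\rho_{e_+}-\rho_{e_-}$ to one half of the sum of $\hat\kappa(\xi)\ee^{-\ii T\nabla\xi\cdot x}$ over the sets $\omega_{e_+}+\Lambda_{e_+}$ and $\omega_{e_-}+\Lambda_{e_-}$. These are disjoint subsets of $\omega_{e_+}+\Lambda_p$. By Lemma~\ref{lem:Forbidden}(2) the sum may be extended to this whole coset, and it then equals $[\overline{\omega_{e_+}}\,\fh_{\Lambda_p}]$, where the bar denotes the conjugate character. The limit in question is therefore at most
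\[
  \frac12\|g\|_{L^1}\int\left|\sum\overline{\omega_{e_+}}\right|\diff\fh_{\Lambda_p}.
\]
By Lemma~\ref{lem:Basis}, if an element of $\Lambda_p$ has the rank of $\eta_{k,p}$, then its symbols of that rank form a multiple of $\eta_{k,p}$. Hence the difference of two of the $K$ symbols $\omega_{e_+}$ is never in $\Lambda_p$. They are thus orthonormal in $L^2(\fh_{\Lambda_p})$, and the last integral is at most $\sqrt K$.
\end{proof}

\subsection{Bound on the polynomial}

On the tube, the function we want is $\sum_es_eZ_{\omega_e}\chi_e$. We must bound it independently of $K$, and extend it to the ball.

\begin{proposition}[bound on the polynomial]
\label{prop:Polynomial}
For all large $T$ there is a polynomial $f$ on $\bbV$ with $|f|\le8$ on $\calB(P')$. As $T\to\infty$:
\begin{enumerate}[(1)]
  \item $f\to0$ uniformly on $\calB(P')\setminus\Sigma_{3\varrho}(\gamma)$.
  \item If $y$ is an interior point of a link $e$, then $(f-s_eZ_{\omega_e}\chi_e)(x+\ii y)\to0$ uniformly for $x\in\overline X$.
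\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: damping.} Let $e$ be a link of strand $k$. Choose a basis $\{\phi_i\}$ of the affine functions that vanish on $\Phi_e$, so small that all the functions $\alpha_e\pm\phi_i$ satisfy the hypotheses of \eqref{eq:Moments2} on $P'$. Let $S_e$ be the average of the $S_{\alpha_e\pm\phi_i}$. For $v_0\ne0$ set
\[
  E_e(v)=v_0^{20TN_k}\,Z_{\omega_e}(\zeta(v))\,\ee^{-TN_kS_e(v)},\qquad \tilde f=\sum_es_eE_e\chi_e,
\]
where the factors of $\chi_e$ are evaluated at $Z_\lambda(\zeta(v))$. Notice that $E_e\circ V=Z_{\omega_e}$.

Until Step 3 we assume that $v\in\calB(P')$ and $|v_0|\ge1/2$. Write $|E_e(v)|=\ee^{-TN_k\calD_e}$, where $\calD_e=\calD_e(v)$ depends neither on $T$ nor on the magnitudes. Averaging \eqref{eq:Moments2} we obtain
\begin{equation}
\label{eq:Damping}
  \E\alpha_e(y)+\vartheta+\sum_i\var(\phi_i)\le C\calD_e .
\end{equation}
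An affine function $\lambda$ that vanishes on $\Phi_e$ satisfies $|\lambda|\le C(\lambda)\alpha_e$ on $P'$, and it is a combination of the $\phi_i$. Thus \eqref{eq:Moments1} and \eqref{eq:Damping} give
\begin{equation}
\label{eq:Tangential}
  |\IM a_\lambda(\zeta(v))|+\var(\lambda)\le C(\lambda)\calD_e .
\end{equation}
Since $|\chi(z)|\le\max\{|z|,|z|^{-1}\}$, for $N_k$ large it follows that
\begin{equation}
\label{eq:OneTerm}
  |E_e\chi_e|\le\ee^{-TN_k\calD_e/2}\le1 .
\end{equation}

By \eqref{eq:Moments1} and \eqref{eq:Damping}, if $\calD_e$ is small then $\IM\zeta(v)$ is close to $\conv\Phi_e$, and this set lies within $2\varrho$ of $\gamma$. Consequently $\tilde f\to0$ uniformly where $\dist(\IM\zeta(v),\gamma)\ge3\varrho$. Moreover, if $y$ is interior to $e$ and $e'\ne e$, then $\calD_{e'}(V(x+\ii y))=\alpha_{e'}(y)>0$. This gives (2) for $\tilde f$.

\emph{Step 2: cancellation.} Call $e$ \emph{active} at $v$ if $|E_e\chi_e|>\epsilon$. By \eqref{eq:OneTerm}, an active link of strand $k$ satisfies
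\begin{equation}
\label{eq:Active}
  T\calD_e\le2\log(1/\epsilon)/N_k .
\end{equation}
If $e$ and $e'$ have no common node, then $\alpha_e+\alpha_{e'}$ is bounded away from zero on $P'$. For large $T$ they cannot both be active. Since the nodes and links form a bipartite graph, all active links end at one node $p$.

If the active links lie on at most three strands, there are at most six of them, and $|\tilde f|\le6+\epsilon LK^2\le7$. Otherwise $p$ is inner. Take one active link on each of the three largest strands that have one. Two of these links, say $e$ and $e'$, lie in the same layer. Let $j$ be a strand through $p$ that is smaller than these three, and let $e_\pm$ be its links at $p$. We claim that
\begin{equation}
\label{eq:Cancel}
  |E_{e_+}\chi_{e_+}-E_{e_-}\chi_{e_-}|\le4\epsilon .
\end{equation}

By \eqref{eq:Tangential} and \eqref{eq:Active}, the numbers $|Z_\lambda(\zeta(v))|$, $\lambda\in\calC(e)$, are as close to one as we wish, provided the magnitude of $\omega_e$ is large enough. We have $|\chi_e|>\epsilon$, so the value of $\chi_e$ at the phases $Z_\lambda/|Z_\lambda|$ exceeds $\epsilon/2$. All the factors of this value lie in $[0,1]$. By \eqref{eq:dj}, $|Z_\lambda-1|\le\epsilon_j/4$ for every cutoff of $e$ created at stage $j$. The same is true for $e'$. By construction, each $\xi\in\calG_{j,p}$ is the difference of such a cutoff of $e$ and one of $e'$, in some order. Hence
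\[
  |Z_\xi(\zeta(v))-1|\le\epsilon_j\qquad\text{for all }\xi\in\calG_{j,p},
\]
and \eqref{eq:epsj} gives $|\chi_{e_\pm}-1|\le\epsilon$.

Next, by \eqref{eq:Independent}, every affine function that vanishes at $p$ is the sum of one that vanishes on $\Phi_e$ and one that vanishes on $\Phi_{e'}$. From \eqref{eq:Moments1} and \eqref{eq:Tangential} we get $|S_{e_\pm}|\le C(\calD_e+\calD_{e'})$. By \eqref{eq:Active}, $TN_j|S_{e_\pm}|\le\epsilon/10$ if the magnitudes of the strands larger than $j$ are large enough. Therefore
\[
  E_{e_+}/E_{e_-}=Z_{\eta_{j,p}}\,\ee^{-TN_j(S_{e_+}-S_{e_-})}
\]
is within $2\epsilon$ of one. Since $|E_{e_\pm}|\le1$, this proves \eqref{eq:Cancel}. The three largest strands have six links at $p$, and all links not yet accounted for are inactive. In conclusion, $|\tilde f|\le6+4\epsilon LK^2\le7$.

\emph{Step 3: truncation.} Let $e$ be on strand $k$ and $M=20TN_k$. We can write
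\[
  E_e\chi_e=v_0^M\,\Psi_e(v'/v_0,v''/v_0)
\]
with $\Psi_e$ entire. On the Euclidean unit ball of its variables we have $|a_{\alpha_e}|\le3$, $|S_e|\le8$ and, for $N_k$ large, $|\chi_e|\le\ee^{TN_k}$. Hence $|\Psi_e|\le\ee^{12TN_k}$ there. On $\calB(P')$ we have $|(v',v'')|\le1/8$, so the homogeneous terms of $\Psi_e$ satisfy $|\Psi_{e,d}(v',v'')|\le\ee^{12TN_k}8^{-d}$. Define
\[
  f=\sum_es_e\sum_{d\le M}v_0^{M-d}\,\Psi_{e,d}(v',v''),
\]
where $M$ depends on $e$. Where $|v_0|\ge1/2$, the terms omitted for $e$ add up to at most $\ee^{12TN_k}8^{-M}$. Where $|v_0|\le1/2$, the terms retained add up to at most $2\ee^{12TN_k}2^{-M}$. Since $2^{20}>\ee^{12}$, as $T\to\infty$ we have $f-\tilde f\to0$ uniformly on the first part of $\calB(P')$, and $f\to0$ uniformly on the second. The result follows from Steps 1 and 2.
\end{proof}

\subsection{The construction at one scale}

Parametrize each link $e$ of layer $\ell$ affinely by $y_e:[(\ell-1)/L,\ell/L]\to\R^n$. Let $\fm_e$ be the image of $\rho_e(x)\diff x\diff\tau$, $x\in X$, under $(x,\tau)\mapsto(x+\ii y_e(\tau),\tau)$, and define
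\begin{equation}
\label{eq:Measure}
  \fm=K^{-2}\sum_e\fm_e .
\end{equation}
A \emph{tour} of a graph is a piecewise affine path that moves along its edges and traverses each of them at least once. We can now collect our estimates.

\begin{theorem}[one scale]
\label{thm:OneScale}
Let $P$ be a base and $\gamma$ a path in $\partial P$. There are numbers $\delta_\nu\to0$, graphs $\Gamma_\nu$, polynomials $f_\nu$, and positive measures $\fm_\nu$ of the form \eqref{eq:Measure}, such that $P_\nu=\conv(P\cup\Gamma_\nu)$ is a base and:
\begin{enumerate}[(1)]
  \item $\Gamma_\nu\subset\partial P_\nu$, and $\Gamma_\nu$ lies within $\delta_\nu$ of $\gamma$. It has a tour $\gamma_\nu$ whose part between any two visits to the same vertex has diameter at most $\delta_\nu$.
  \item $|f_\nu|\le8$ on $\calB(P_\nu)$, and $|f_\nu|\le\delta_\nu$ on $\calB(P_\nu)\setminus\Sigma_{\delta_\nu}(\gamma)$.
  \item $\fm_\nu\to\fm_\gamma$ and $f_\nu\fm_\nu\to\frac12\fm_\gamma$.
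  \item For every $g\in C_0^\infty(Q)$ we have $\sup_u\left|\int u\,\calL_\gamma g\diff\fm_\nu\right|\to0$. The supremum is over CR functions on $\Gamma_\nu$ over $X_{2\delta_\nu}$ with $|u|\le1$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use the construction with $\varrho=\varrho_\nu\to0$, put $\delta_\nu=6\varrho_\nu$, and choose $T=T_\nu$ at the end.

For $2\le\ell\le L-1$, the links of layer $\ell$ form a complete bipartite graph. Together with their fins they form a connected piece of $\Gamma$. We attach the first and last layers to the neighboring pieces, and traverse the pieces one after the other. A vertex belongs to at most two pieces, which are consecutive, and their union has diameter at most $6\varrho$. This proves (1). For large $T$, (2) follows from Proposition~\ref{prop:Polynomial}.

As $T\to\infty$, the weight $\rho_e$ converges weak-$*$ to one. By Proposition~\ref{prop:Polynomial}(2) and \eqref{eq:Weight}, over each interior point of $e$ the product $f\rho_e$ converges weak-$*$ to the constant $\frac12\sum_\xi c_e(\xi)\hat\kappa(\omega_e+\xi)$. By \eqref{eq:Fejer} this is within $\varrho$ of $1/2$. Since $|y_e-\gamma|\le2\varrho$, (3) holds if $T_\nu$ grows fast enough.

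It remains to prove (4). Let $\varrho$ be so small that $g$ is supported in $X_{12\varrho}\times(0,1)$, and put $\tilde g=g+\ii(\beta-\gamma)\cdot\nabla_xg$. Then
\[
  \calL_\beta\tilde g=\calL_\gamma g+\ii(\beta-\gamma)\cdot\calL_\beta\nabla_xg .
\]
We know that $|\beta-\gamma|\le\varrho$, that the length of $\beta$ is bounded, and that $|y_e'-\beta'|\le2\varrho$. Thus, for large $T$,
\[
  \int u\,\calL_\gamma g\diff\fm=K^{-2}\sum_e\int u\,\calL_{y_e}\tilde g\diff\fm_e+O(\varrho),
\]
with a constant that depends only on $g$, $P$ and $\gamma$. Since $\rho_e$ is constant in the direction of $e$, we have $\rho_e\calL_{y_e}\tilde g=\calL_{y_e}(\rho_e\tilde g)$. By \eqref{eq:CR}, each integral on the right reduces to boundary terms at the two nodes of $e$. The terms at steps $0$ and $L$ vanish. At an inner node, the terms add up to the integral in Proposition~\ref{prop:Jump}, up to sign. There are fewer than $LK$ inner nodes, so that
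\[
  \limsup_{T\to\infty}\ \sup_u\left|\int u\,\calL_\gamma g\diff\fm\right|\le C\left(\varrho+K^{-2}LK\sqrt K\right)\le2C\varrho .
\]
Fix a sequence of test functions such that every $g\in C_0^\infty(Q)$ is a $C^1$ limit of members supported in a common compact subset of $Q$. Choose $T_\nu$ so that the supremum is at most $3C\varrho_\nu$ for those among the first $\nu$ members to which the estimate applies. As the masses of $\fm_\nu$ are bounded, (4) follows.
\end{proof}

\section{Iteration of the construction}
\label{sec:Iteration}

The tour $\gamma_\nu$ is again a path in the boundary of a base, and so we can repeat the construction along it. After $m$ repetitions the mean of the polynomial is $m/2$, while its variance is only of order $m$.

\begin{theorem}[several scales]
\label{thm:Iteration}
Let $P$ be a base, $\gamma$ a path in $\partial P$, and $m\in\N$. There are numbers $\delta_\nu\to0$, finite sets $Y_\nu$ within $\delta_\nu$ of $\gamma$, bases $P_\nu=\conv(P\cup Y_\nu)$, polynomials $f_\nu$, and positive measures $\fm_\nu$ on $\calW(P_\nu)\times[0,1]$ such that:
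\begin{enumerate}[(1)]
  \item $|f_\nu|\le9m$ on $\calB(P_\nu)$, and $|f_\nu|\le\delta_\nu$ on $\calB(P_\nu)\setminus\Sigma_{\delta_\nu}(\gamma)$.
  \item $\fm_\nu\to\fm_\gamma$ and $f_\nu\fm_\nu\to\frac m2\fm_\gamma$. Every limit point of $|f_\nu-\frac m2|^2\fm_\nu$ is at most $100m\,\fm_\gamma$.
  \item For every $g\in C_0^\infty(Q)$ we have $\sup_F\left|\int F\,\calL_\gamma g\diff\fm_\nu\right|\to0$. The supremum is over functions holomorphic near $\calW(P_\nu)$ with $|F|\le1$ on $\calW(P_\nu)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The case $m=1$ is contained in Theorem~\ref{thm:OneScale}. Assume that the statement holds for $m$, for all bases and paths. Let $\delta_\nu$, $\Gamma_\nu$, $P_\nu$, $\gamma_\nu$, $f_\nu$ and $\fm_\nu$ be given by Theorem~\ref{thm:OneScale}. For the time being we fix $\nu$. Applying the induction hypothesis to $P_\nu$ and $\gamma_\nu$ we obtain sequences $P_{\nu\iota}$, $f_{\nu\iota}$ and $\fm_{\nu\iota}$, indexed by $\iota$.

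For each edge of $\Gamma_\nu$ select one time interval in which the tour traverses it. By \eqref{eq:Measure}, $\fm_\nu$ is the image of $w\,\fm_{\gamma_\nu}$ under a map $(\zeta,t)\mapsto(\zeta,\tau(t))$. Here $w(x,t)\ge0$ is bounded, and vanishes outside the intervals selected for the links. On each of these intervals $w$ is continuous and $\tau$ is affine and not constant. Let $\fm^*_{\nu\iota}$ be the image of $w\,\fm_{\nu\iota}$ under the same map, and set
\[
  f^*_{\nu\iota}=f_\nu+f_{\nu\iota}.
\]
We examine these objects as $\iota\to\infty$.

Since $P_{\nu\iota}\to P_\nu$, for large $\iota$ we have $|f_\nu|\le9$ on $\calB(P_{\nu\iota})$, and $|f_\nu|\le2\delta_\nu$ on $\calB(P_{\nu\iota})\setminus\Sigma_{\delta_\nu}(\gamma)$. The tour lies within $\delta_\nu$ of $\gamma$. Hence, for large $\iota$, the polynomial $f^*_{\nu\iota}$ satisfies (1) with $m+1$ and $3\delta_\nu$.

By the induction hypothesis,
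\[
  \fm^*_{\nu\iota}\to\fm_\nu,\qquad\left(f_{\nu\iota}-\tfrac m2\right)\fm^*_{\nu\iota}\to0,
\]
and every limit point of $|f_{\nu\iota}-\frac m2|^2\fm^*_{\nu\iota}$ is at most $100m\,\fm_\nu$. In particular, $f^*_{\nu\iota}\fm^*_{\nu\iota}\to(f_\nu+\frac m2)\fm_\nu$. In the identity
\[
  \left|f^*_{\nu\iota}-\tfrac{m+1}2\right|^2=\left|f_\nu-\tfrac12\right|^2+\left|f_{\nu\iota}-\tfrac m2\right|^2+2\RE\left(\overline{f_\nu-\tfrac12}\right)\left(f_{\nu\iota}-\tfrac m2\right)
\]
the first term is at most $100$. The last one, multiplied by $\fm^*_{\nu\iota}$, tends to zero, because $f_\nu$ is a fixed continuous function. Thus, every limit point of $|f^*_{\nu\iota}-\frac{m+1}2|^2\fm^*_{\nu\iota}$ is at most $100(m+1)\fm_\nu$.

Finally, let $F_\iota$ be holomorphic near $\calW(P_{\nu\iota})$ and bounded by one on this set. Along a subsequence $F_\iota\fm_{\nu\iota}\to U\fm_{\gamma_\nu}$, with $|U|\le1$. By (3) for $m$, the function $U$ is CR along $\gamma_\nu$. By Lemma~\ref{lem:BT} and Theorem~\ref{thm:OneScale}(1), its values at all visits to the same vertex agree on $X_{2\delta_\nu}$. Its restrictions to the selected intervals therefore define a CR function $u$ on $\Gamma_\nu$ over $X_{2\delta_\nu}$. If $g$ is supported in $X_{2\delta_\nu}\times(0,1)$, then along this subsequence
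\[
  \int F_\iota\,\calL_\gamma g\diff\fm^*_{\nu\iota}\to\int u\,\calL_\gamma g\diff\fm_\nu .
\]
It follows that $\limsup_\iota\sup_F|\int F\calL_\gamma g\diff\fm^*_{\nu\iota}|$ does not exceed the supremum in Theorem~\ref{thm:OneScale}(4).

All the properties we need can be checked on countably many test functions. Hence, if $\iota(\nu)$ grows fast enough, the sequences $P_{\nu\iota(\nu)}$, $f^*_{\nu\iota(\nu)}$ and $\fm^*_{\nu\iota(\nu)}$ satisfy the statement for $m+1$.
\end{proof}

\section{The fibers}
\label{sec:Fibers}

We now specialize to the great circles
\begin{equation}
\label{eq:Circle}
  \gamma(\tau)=r\left(\cos(2\pi\tau)\,\mathbf a+\sin(2\pi\tau)\,\mathbf b\right),
\end{equation}
with $\mathbf a,\mathbf b\in\R^n$ orthonormal. Each of them is the imaginary part of the boundary of an analytic disc through the origin.

\begin{proposition}[almost annihilating measures]
\label{prop:Measure}
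Let $P$ be a base whose boundary contains the circle \eqref{eq:Circle}, and let $\eps,\delta\in(0,r)$. There are a finite set $Y$ within $\eps$ of $\gamma$, a base $P'=\conv(P\cup Y)$, a polynomial $f$, and a probability measure $\mu$ on $\calW(P')$ such that
\[
  |f|\le9\ \text{ on }\calB(P'),\qquad|f|\le\eps\ \text{ on }\calB(P')\setminus\Sigma_\delta(\gamma),\qquad\int\left|f-\tfrac12\right|\diff\mu\le\eps,
\]
and, for $i=1,\ldots,n$ and every $F$ holomorphic near $\calW(P')$,
\[
  \left|\int\zeta_iF\diff\mu\right|\le\eps\max_{\calW(P')}|F| .
\]
\end{proposition}
\begin{proof}
Let $z(\tau)=\ii r\ee^{2\pi\ii\tau}(\mathbf a-\ii\mathbf b)$, so that $\IM z=\gamma$ and $|\RE z|=r$. Let $\phi$ be a smooth probability density supported in $\{|x|\le\eps/2\}$, and put $w(x,\tau)=\phi(x-\RE z(\tau))$. Apply Theorem~\ref{thm:Iteration} with $m\ge400/\eps^2$. Then $\int w\diff\fm_\nu\to1$ and
\[
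  \limsup_\nu\int\left|f_\nu/m-\tfrac12\right|^2w\diff\fm_\nu\le100/m\le\eps^2/4 .
\]

Let $F_\nu$ be as in Theorem~\ref{thm:Iteration}(3). Along a subsequence $F_\nu\fm_\nu\to U\fm_\gamma$, where $|U|\le1$ and $U$ is CR along $\gamma$. Thus
\[
  \int\zeta_iF_\nu\,w\diff\fm_\nu\to\int\!\!\int_0^1\phi(x)\left(x_i+z_i(\tau)\right)U(x+\RE z(\tau),\tau)\diff\tau\diff x .
\]
The term with $x_i$ is at most $\eps/2$ in modulus. For the other one we use Lemma~\ref{lem:BT} with $I=[0,1]$ and $\delta=5r/2$, which applies because $|x+\RE z(\tau)|\le2r$. It shows that this term is the limit of
\[
  \int\phi(x)\int_0^1z_i(\tau)\,G_R(x+z(\tau))\diff\tau\diff x,
\]
and the inner integral vanishes by the mean value property. Therefore
\[
  \limsup_\nu\ \sup_F\left|\int\zeta_iF\,w\diff\fm_\nu\right|\le\eps/2 .
\]
For large $\nu$ we take $Y=Y_\nu$, $f=f_\nu/m$, and as $\mu$ the normalized projection of $w\,\fm_\nu$ to $\C^n$.
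\end{proof}

Using infinitely many disjoint circles we arrive at the main result. As usual, $\mathfrak c$ is the cardinality of the continuum.

\begin{theorem}[nontrivial fibers]
\label{thm:Main}
The following statements hold.
\begin{enumerate}[(1)]
  \item There is a bounded convex domain $\Omega\subset\C^{20}$, with $0\in\Omega$, such that $\calM_0(\Omega)$ contains at least $2^{\mathfrak c}$ characters. Moreover, \eqref{eq:Goal} holds for some $f\in H^\infty(\Omega)$ and some character $\varphi$.
  \item There are a norm on $\C^{231}$, with open unit ball $B$, and a point $v_*\in B$, such that $\calM_{v_*}(B)$ contains at least $2^{\mathfrak c}$ characters.
\end{enumerate}
The same is true in all higher dimensions.
\end{theorem}
\begin{proof}
Let $\{\mathbf e_i\}$ be the canonical basis of $\R^n$. For $j\in\N$ let $\gamma_j$ be the circle \eqref{eq:Circle} with
\[
  \mathbf a=\cos(1/j)\mathbf e_1+\sin(1/j)\mathbf e_3,\qquad\mathbf b=\cos(1/j)\mathbf e_2+\sin(1/j)\mathbf e_4 .
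\]
Each $\gamma_j$ is at a positive distance $3\delta_j\le2r$ from the union of the others. The sets $\Sigma_j=\Sigma_{\delta_j}(\gamma_j)$ are pairwise disjoint, and none of them contains $V(0)$.

Start with $P^0=\{|y|\le r\}$. At step $j$ apply Proposition~\ref{prop:Measure} to $P^{j-1}$ and $\gamma_j$, with $\delta=\delta_j$ and $\eps=\eps_j\le2^{-j}r$. This gives $P^j=\conv(P^{j-1}\cup Y_j)$, $f_j$ and $\mu_j$. We impose two more conditions on $\eps_j$.

First, $Y_j$ must satisfy $y\cdot y'\le r^2$ for all $y\in Y_j$ and all $y'$ on the other circles. This holds for small $\eps_j$, and it guarantees that the later circles lie in $\partial P^j$. Second, let $P$ be the closure of $\bigcup_jP^j$. It is a base, and it lies within $\sup_{l>j}\eps_l$ of $P^j$. By continuity we can choose the later $\eps_l$ so small that, for every $j$,
\begin{equation}
\label{eq:FinalBounds}
  |f_j|\le10\ \text{ on }\calB(P),\qquad|f_j|\le2^{1-j}\ \text{ on }\calB(P)\setminus\Sigma_j .
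\end{equation}

Let $\Omega=X+\ii\operatorname{int}P$, let $B$ be the interior of $\calB(P)$, and let $v_*=V(0)\in B$. The norm of $V(\zeta)$ is plurisubharmonic, at most one on $\Omega$, and less than one at the origin. By the maximum principle, $V(\Omega)\subset B$. For $S\subset\N$ define
\[
  f_S=\sum_{j\in S}\left(f_j-f_j(v_*)\right).
\]
By \eqref{eq:FinalBounds} and the disjointness of the $\Sigma_j$, the series converges pointwise on $\calB(P)$, with uniformly bounded partial sums. Hence $f_S\in H^\infty(B)$ and $f_S(v_*)=0$.

Let $\tilde\mu_j$ be the image of $\mu_j$ under $\zeta\mapsto t_j\zeta$, where $t_j<1$ is so close to one that $\int|f_j-\frac12|\diff\tilde\mu_j\le2^{1-j}$. This measure has compact support in $\Omega$. If $F\in H^\infty(\Omega)$, then $F(t_j\zeta)$ is holomorphic near $\calW(P)$, and so
\begin{equation}
\label{eq:Annihilate}
  \left|\int\zeta_iF\diff\tilde\mu_j\right|\le2^{-j}\|F\|_\infty .
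\end{equation}
In addition, \eqref{eq:FinalBounds} shows that $\tilde\mu_j(V^{-1}(\Sigma_j))\to1$.

Let $\mathcal U$ be a free ultrafilter on $\N$, and set
\[
  \Lambda(F)=\lim_{\mathcal U}\int F\diff\tilde\mu_j,\qquad
  \mathcal I=\left\{F\in H^\infty(\Omega):\Lambda(FG)=0\text{ for all }G\in H^\infty(\Omega)\right\}.
\]
Since $\Lambda(1)=1$, $\mathcal I$ is a proper ideal. By \eqref{eq:Annihilate} it contains the coordinates, and thus all polynomials in $\zeta$ that vanish at the origin.

Put $c_S=1/2$ if $S\in\mathcal U$ and $c_S=0$ otherwise. We claim that $f_S\circ V-c_S\in\mathcal I$. Fix $J\in\N$. The terms of $f_S$ with index at most $J$ are polynomials that vanish at $v_*$, so they contribute an element of $\mathcal I$. For $j>J$, the sum of the other terms differs on $\calB(P)\cap\Sigma_j$ by at most $2^{2-J}$ from $f_j$ if $j\in S$, and from zero if $j\notin S$. Consequently,
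\[
  \left|\Lambda\left((f_S\circ V-c_S)G\right)\right|\le2^{2-J}\|G\|_\infty .
\]
Letting $J\to\infty$ proves the claim.

The ideal $\mathcal I$ lies in the kernel of a character $\varphi_{\mathcal U}$. This character belongs to $\calM_0(\Omega)$, and $\varphi_{\mathcal U}(f_S\circ V)=c_S$ for every $S$. Different ultrafilters give different characters, and there are $2^{\mathfrak c}$ free ultrafilters. With $f=f_\N\circ V$ we get \eqref{eq:Goal}. This proves (1).

The map $F\mapsto\varphi_{\mathcal U}(F\circ V)$ is a character of $H^\infty(B)$. The components of $V$ are polynomials, so it lies in $\calM_{v_*}(B)$. These characters are again distinguished by the functions $f_S$, which proves (2). For higher dimensions, take the product with a polydisc and restrict functions to the central slice.
\end{proof}

\begin{corollary}[cluster values and division]
\label{cor:Consequences}
Let $B$ and $v_*$ be as in Theorem~\ref{thm:Main}. There is $f\in H^\infty(B)$, with $f(v_*)=0$, for which:
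\begin{enumerate}[(1)]
  \item The cluster set of $f$ at $v_*$ is $\{0\}$, but $f$ takes the value $1/2$ on the fiber over $v_*$.
  \item The components of $v-v_*$ and the function $f-\frac12$ are jointly bounded away from zero on $B$, but they generate a proper ideal of $H^\infty(B)$.
  \item No power of $f$ belongs to the closure of the ideal generated by the components of $v-v_*$.
\end{enumerate}
The same holds for $\Omega$ at the origin.
\end{corollary}
\begin{proof}
Take $f=f_\N$. It is continuous at $v_*$, and there is a character that annihilates the components of $v-v_*$ and takes the value $2^{-k}$ on $f^k$.
\end{proof}

\begin{remark}[scope]
We have not tried to minimize the dimensions. The point $v_*$ is not the center of $B$, and our argument says nothing about the fiber over the center. By \cite{Grange}, no example can have a boundary of class $C^{1+\eps}$.
\end{remark}

\appendix

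\section{Proof of Lemma~\ref{lem:Moments}}
\label{app:Moments}

We have $\E c=|v_0|\ge1/2$. Write $\langle g\rangle=\E[cg]/|v_0|$ and $b=a_\alpha-\E a_\alpha$. By the definition of $V$,
\[
  a_\alpha(\zeta(v))-\E a_\alpha=\langle b\rangle,\qquad S_\alpha(v)=\langle b^2\rangle-\langle b\rangle^2 .
\]
Since $\E b=0$ we have $\langle b\rangle=\E[(c-1)b]/|v_0|$, and the Cauchy--Schwarz inequality gives the first bound in \eqref{eq:Moments1}. The second one follows from it and from
\begin{equation}
\label{eq:Theta}
  \vartheta=\E|c|^2-2|v_0|+1\le(1+\eps_*)^2 .
\end{equation}

Assume now that $1/2\le|\nabla\alpha|\le2$ and $\min_P\alpha=0$. Then $|b|\le24r\le1/8$, $0\le\alpha\le1/8$ on $P$, and $\alpha(0)\ge r/2$. Abbreviate $\Theta=\sqrt{\vartheta\var(\alpha)}$. Since $\E|c-|v_0||^2\le\vartheta$,
\[
  |\langle b^2\rangle-\E b^2|=\frac{|\E[(c-|v_0|)b^2]|}{|v_0|}\le\frac\Theta4,\qquad
  |\langle b\rangle|^2\le4\Theta^2\le\frac{1+\eps_*}2\,\Theta .
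\]
Moreover, $\RE\E b^2=\var(\alpha)-2\E(\IM b)^2\ge\var(\alpha)-\frac14\E\alpha(y)$. Combining these bounds with \eqref{eq:Moments1} we obtain
\[
  \IM a_\alpha(\zeta(v))+\RE S_\alpha(v)\ge\tfrac34\E\alpha(y)+\var(\alpha)-3\Theta\ge\tfrac34\E\alpha(y)+\tfrac12\var(\alpha)-\tfrac92\vartheta .
\]
On the event $|c|\ne1$ we have $y=0$, so its probability is at most $2\E\alpha(y)/r$. By the identity in \eqref{eq:Theta},
\[
  20\log|v_0|\le20(|v_0|-1)=10\left(\E|c|^2-1-\vartheta\right)\le\frac{60\eps_*}r\,\E\alpha(y)-10\vartheta\le\tfrac14\E\alpha(y)-10\vartheta .
\]
The last two estimates give \eqref{eq:Moments2}. \qed

\section{Proof of Lemma~\ref{lem:Polygon}}
\label{app:Polygon}

Convex bodies with smooth boundary of positive curvature are dense in the Hausdorff metric \cite[Section 3.4]{Schneider}. Choose such a body $P^+$ with $P\subset\operatorname{int}P^+\subset(1+\varrho)P$. Its gauge is Lipschitz with constant $1/r$. Hence, if we mollify $\gamma$ and project it radially onto $\partial P^+$, we obtain a smooth path within $\varrho/4$ of $\gamma$ whose length is bounded independently of $\varrho$. Since $\dim\partial P^+\ge3$, a perturbation that is small in $C^1$ turns it into a smooth embedding $b:[0,1]\to\partial P^+$, with $|b-\gamma|\le\varrho/2$.

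Let $\mathbf n(t)$ be the outer unit normal at $b(t)$, and set $A_t(y)=\mathbf n(t)\cdot(b(t)-y)$. By positivity of the curvature and compactness, there is $c_0>0$ such that for every $t$:
\begin{enumerate}[$\bullet$]
  \item The function $s\mapsto A_t(b(s))$ is strictly convex for $|s-t|\le c_0$, with minimum zero at $s=t$.
  \item We have $A_t(b(s))\ge c_0$ for $|s-t|\ge c_0$, and $A_t\ge c_0$ on $P$.
\end{enumerate}
Take $L$ large and $y_\ell=b(\ell/L)$. The difference $A_t(y_\ell)-A_t(y_{\ell-1})$ is positive at $t=(\ell-1)/L$ and negative at $t=\ell/L$. At some intermediate $t$ the two values therefore coincide, and their common value $c_1$ is $O(L^{-2})$. For large $L$, the function $h_\ell=A_t-c_1$ and the inscribed polygon have all the stated properties. \qed

\end{document}
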